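\documentclass[reqno, 12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\newterm}{\textsf}
\newcommand{\dbcoh}[1]{\operatorname{D}^{\operatorname{b}}(\operatorname{coh }#1)}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\Ku}{\operatorname{Ku}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\coh}{\operatorname{H}}
\newcommand{\m}{\mathfrak{m}}
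\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\O{\mathcal{O}}
\def\P{\mathbb{P}}

\title[Indecomposability of Kuznetsov components]{On the indecomposability of Kuznetsov components of Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\begin{document}
\renewcommand{\labelenumi}{\emph{\alph{enumi})}}

\begin{abstract}
 Let $X \subset \P^{N-1}$ be a smooth complex Fano hypersurface of degree $d \geq 3$. We prove that the Kuznetsov component of $X$ has no nontrivial semi-orthogonal decomposition, and in particular contains no phantom, whenever the residue of $-N$ modulo $d$ is less than $d/2$. In each degree this covers at least half of all dimensions. The proof moves a graded matrix factorization to the zero potential, where it acquires an action of $\op{SL}_2$.
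\end{abstract}

\maketitle

\section{Introduction}

A semi-orthogonal decomposition breaks a triangulated category into smaller pieces, and one would like to know when the pieces can be broken no further. A category with no nontrivial semi-orthogonal decomposition is called indecomposable. This property is hard to verify because a component may be a phantom, invisible to the Grothendieck group and to Hochschild homology. By a theorem of J. Krah, phantoms occur already on rational surfaces \cite{Krah}.

Consider a smooth complex hypersurface $X \subset \P^{N-1}$ of degree $d < N$. It has a semi-orthogonal decomposition
\begin{equation} \label{eq: standard}
 \dbcoh{X} = \langle \Ku(X), \O_X, \ldots, \O_X(N-d-1) \rangle,
\end{equation}
which defines the Kuznetsov component, $\Ku(X)$. For quadrics and for cubic surfaces, $\Ku(X)$ has a full exceptional collection. In the remaining cases one has the following basic problem.

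\begin{question} \label{question: main}
 Assume that $d \geq 3$ and $\op{dim} X \geq 3$. Is $\Ku(X)$ indecomposable?
\end{question}

A. Kuznetsov showed that $\Ku(X)$ is a fractional Calabi-Yau category, and that it is Calabi-Yau when $d$ divides $N$ \cite{KuzCY}. In the latter case an argument of T. Bridgeland gives a positive answer, see \cite{Bri} and \cite[Section 5]{KuzCY}. Cubic surfaces show that this argument cannot extend to all fractional Calabi-Yau categories, as is pointed out in \cite{KuzRat}. For cubic threefolds, Question~\ref{question: main} was recorded by L. Pertusi and P. Stellari \cite[Question 2.13]{PS}.

Let $r$ be the integer determined by
\begin{displaymath}
 0 \leq r < d, \qquad N + r \equiv 0 \pmod d.
\end{displaymath}
Our main result is the following.

\begin{theorem} \label{thm: main}
 Let $X \subset \P^{N-1}$ be a smooth complex hypersurface of degree $d$, with $3 \leq d < N$. If $2r < d$, then $\Ku(X)$ is indecomposable.
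\end{theorem}

No genericity is assumed. For each degree, the theorem answers Question~\ref{question: main} for $\lceil d/2 \rceil$ of the $d$ residue classes of the dimension, one of which is the Calabi-Yau class. We do not settle the cases with $2r \geq d$; the obstacle is described in Remark~\ref{rem: remaining}.

\begin{corollary} \label{cor: main}
 Under the hypotheses of Theorem~\ref{thm: main}, the category $\Ku(X)$ contains no exceptional object and no phantom, and $\O_X, \ldots, \O_X(N-d-1)$ is not part of any longer exceptional collection.
\end{corollary}

By a theorem of D. Orlov \cite{Orl09}, $\Ku(X)$ is equivalent to the category $\cT_w$ of graded matrix factorizations of the equation $w \in \C[x_1,\ldots,x_N]$ of $X$. We recall this in Section~\ref{sec: background}. Forms of degree $r$ give natural transformations from the identity of $\cT_w$ to a shift of its Serre functor. They play the role that sections of the canonical bundle play in the work of K. Kawatani and S. Okawa \cite{KO}. In Section~\ref{sec: jacobian}, we show that, in any decomposition of $\cT_w$ into two components, these forms all act by zero on one of the two.

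Since polynomials act nilpotently on $\cT_w$, this is not yet a contradiction. When $r=1$, it forces the objects of that component to be sums of shifts and twists of the stabilized residue field, and one could finish quickly. For $r \geq 2$ no such description is available. The substance of the paper is therefore the next statement, in which $\m = (x_1,\ldots,x_N)$.

\begin{theorem} \label{thm: annihilated}
 Let $w$ be a form of degree $d \geq 3$ in $N \geq d$ variables which defines a smooth hypersurface. Let $\cB \subseteq \cT_w$ be an admissible subcategory whose objects are annihilated by $\m^{\ell}$, where $1 \leq \ell < d/2$. Then $\cB = 0$ or $\cB = \cT_w$.
\end{theorem}

To prove it, we study the projection to $\cB$ of the stabilized residue field, much as A. Pirozhkov studies projections of skyscraper sheaves on $\P^2$ \cite{Pir}. In Section~\ref{sec: potential}, a finite determinacy argument turns this projection into a factorization of the zero potential with the same endomorphism complex. The zero potential is preserved by all linear substitutions, and in Section~\ref{sec: weights} we show that the new factorization is equivariant for a suitable copy of $\op{SL}_2$. Its highest and lowest weight spaces are then isomorphic, and this isomorphism violates semi-orthogonality unless the projection is trivial. No additive invariant of $\cB$ enters, which is why phantoms are excluded as well. The proofs are completed in Section~\ref{sec: applications}.

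\section{Background} \label{sec: background}

We work over $\C$. Fix $d \geq 3$, and let $R = \C[x_1,\ldots,x_N]$ have its standard grading.

\subsection{Factorizations}

It will be important to allow arbitrary potentials $w \in R_d$, including $w=0$. Set
\begin{displaymath}
 S := R[p,p^{-1}], \qquad \op{deg} x_i = (0,1), \qquad \op{deg} p = (2,-d).
\end{displaymath}
The first degree is called \newterm{cohomological} and the second \newterm{internal}. Signs, including those in the commutator $[-,-]$, are governed by the cohomological degree. All $S$-modules are bigraded, and $\Hom_S$ denotes the span of the homogeneous maps. We will use the following observation several times: if $M$ is free of finite rank, then $M$ is finite dimensional in each bidegree, and in a fixed bidegree $\m^k M$ vanishes for $k \gg 0$.

\begin{definition}
 A \newterm{factorization} of $w \in R_d$ is an $S$-module $E$ with an endomorphism $D$ of bidegree $(1,0)$ such that $D^2 = pw$. It is \newterm{finite} if $E$ is free of finite rank, and \newterm{minimal} if it is finite and $D(E) \subseteq \m E$.
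\end{definition}

A factorization of zero is a dg $S$-module. If $E$ and $F$ are factorizations of the same potential, then $\Hom_S(E,F)$ is a dg $S$-module with differential $[D,-]$. Its part of internal degree zero makes the finite factorizations into a pre-triangulated dg-category. The homotopy category, $\cT_w$, is the usual category of graded matrix factorizations. Writing $(j)$ for the shift of internal degree, we have
\begin{displaymath}
 \Hom_{\cT_w}(E,F(j)[i]) = \coh^i(\Hom_S(E,F))_j,
\end{displaymath}
and multiplication by $p$ gives $(d) \cong [2]$. By splitting off contractible summands, one sees that each object of $\cT_w$ is isomorphic to a minimal one. The symbol $\Hom^{\bullet}$ denotes the sum over all cohomological shifts.

\begin{definition}
 A finite factorization $E$ is \newterm{annihilated by $\m^{\ell}$} if $f \cdot \op{id}_E$ is null-homotopic for all $f \in R_{\ell}$. Equivalently, $\m^{\ell}$ annihilates the cohomology of $\End_S(E)$.
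\end{definition}

\subsection{Duality and the residue field}

The facts in this subsection are standard. We include the short arguments because we need them for the zero potential and for modules of infinite rank. Let $S_0 \subseteq S$ be the subring generated by $p^{\pm 1}$ and $n$ of the variables, where $0 \leq n \leq N$. A bigraded $S_0$-module has finite length exactly when it has finite rank over $\C[p,p^{-1}]$.

\begin{lemma} \label{lem: dg modules}
 \leavevmode
 \begin{enumerate}
  \item Let $F$ be a dg $S_0$-module whose underlying module is projective. If $F$ is acyclic, then it is contractible. In general, $\Hom_{S_0}(F,-)$ computes $\RHom_{S_0}(F,-)$.
  \item If $U$ and $V$ are dg $S_0$-modules with cohomology of finite length, then $\Ext^i_{S_0}(U,V)_j$ is dual to $\Ext^{n-i}_{S_0}(V,U)_{-n-j}$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 The category of bigraded $S_0$-modules has global dimension $n$. If $F$ is acyclic, its module of cycles $Z$ sits in an exact sequence $0 \to Z \to F \to Z[1] \to 0$. Thus $Z$ is a syzygy of arbitrarily high order, so it is projective. The sequence splits, and $F$ is contractible. For general $F$, apply this to the cone of a semi-free resolution of $F$. This proves a).

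 A dg-module with finitely generated cohomology is perfect, by induction on the projective dimension of its cohomology. Let $M$ have cohomology of finite length. Then $\RHom_{S_0}(M,S_0) \cong \RHom_{S_0}(M,\mathbf{R}\Gamma S_0)$, where $\mathbf{R}\Gamma$ is local cohomology along the $n$ variables. The module $\mathbf{R}\Gamma S_0$ is the graded $\C$-dual of $S_0$, shifted to have a socle element in bidegree $(n,-n)$. Hence
 \begin{equation} \label{eq: local duality}
  \coh^i(\RHom_{S_0}(M,S_0))_j \cong \left( \coh^{n-i}(M)_{-n-j} \right)^*.
 \end{equation}
 Taking $M = \RHom_{S_0}(V,U)$, whose dual is $\RHom_{S_0}(U,V)$, gives b).
\end{proof}

Suppose that $w$ defines a smooth hypersurface. Since $p \, \partial_i w = [D,\partial_i D]$, the dg-module $\Hom_S(E,F)$ has cohomology of finite length for all $E,F \in \cT_w$. Equation~\eqref{eq: local duality} then gives Serre duality,
\begin{equation} \label{eq: Serre}
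 \Hom_{\cT_w}(E,F)^* \cong \Hom_{\cT_w}(F,E(-N)[N]).
\end{equation}

\begin{definition}
 Let $\kappa := S/\m S$, with zero differential. It is a factorization of every $w \in R_d$. Write $w = \sum x_i w_i$ with $w_i \in R_{d-1}$. The \newterm{stabilized residue field} is the minimal factorization
 \begin{displaymath}
  K := S \otimes_{\C} \Lambda(e_1,\ldots,e_N), \qquad D = \sum_i x_i \frac{\partial}{\partial e_i} + p \sum_i w_i e_i,
 \end{displaymath}
 where each $e_i$ has bidegree $(-1,1)$.
\end{definition}

The next lemma is a graded form of results of T. Dyckerhoff \cite{Dyc}.

\begin{lemma} \label{lem: residue field}
 Let $E$ and $F$ be minimal factorizations of $w$.
 \begin{enumerate}
  \item The projection $K \to \kappa$ induces a quasi-isomorphism from $\Hom_S(E,K)$ to $\Hom_S(E,\kappa)$. The latter has zero differential.
  \item If $\Hom_S(E,F)$ is acyclic, then $E=0$ or $F=0$.
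  \item If $N \geq d$, then $\Hom^{\bullet}_{\cT_w}(K(i),K(j)) \neq 0$ for all $i,j \in \Z$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Let $K'$ be the kernel of $K \to \kappa$. On $\Hom_S(E,K')$, the Koszul differential $\sum x_i \partial/\partial e_i$ has a $\C$-linear contracting homotopy which raises exterior degree by one. The other terms of the differential do not lower exterior degree. So the commutator of this homotopy with the full differential is unipotent, hence invertible, and $\Hom_S(E,K')$ is acyclic. The last claim of a) follows from minimality.

 In b), the dg-module $\Hom_S(E,F)$ is contractible by Lemma~\ref{lem: dg modules}. Its reduction modulo $\m$ is contractible and has zero differential, so it vanishes.

 By a), $\Hom^{\bullet}_{\cT_w}(K(i),K(j))$ is dual to the sum of the spaces $\Lambda^q \C^N$ with $q \equiv i-j \pmod d$. This gives c).
\end{proof}

\subsection{Semi-orthogonal decompositions and a theorem of Orlov}

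We write $\cT = \langle \cA, \cB \rangle$ if $\cA$ and $\cB$ are strictly full triangulated subcategories with $\Hom(\cB,\cA) = 0$ such that each $T \in \cT$ fits into a triangle $B \to T \to A$ with $B \in \cB$ and $A \in \cA$. The category $\cT$ is \newterm{indecomposable} if this forces $\cA = 0$ or $\cB = 0$. A subcategory $\cB$ is \newterm{admissible} if its inclusion has both adjoints, and in that case $\cT = \langle \cB^{\perp}, \cB \rangle$. A \newterm{phantom} is a nonzero admissible subcategory whose Grothendieck group and Hochschild homology vanish. Components of semi-orthogonal decompositions of $\dbcoh{X}$, and hence of $\Ku(X)$, are admissible \cite{BK}.

\begin{theorem}[Orlov] \label{thm: Orlov}
 If $w \in R_d$ defines a smooth hypersurface $X$ and $d < N$, then $\Ku(X) \cong \cT_w$.
\end{theorem}

\begin{proof}
 See \cite{Orl09}, and \cite[Theorem 6.13]{BFK} for the dg-version.
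\end{proof}

From now on, endofunctors of $\cT_w$ are understood to be quasi-functors of its dg-enhancement, and morphisms between them are taken in the derived category of bimodules. Multiplication by $f \in R_j$ is such a morphism, $\Id \to (j)$. Let $J := R/(\partial_1 w, \ldots, \partial_N w)$ be the Jacobian ring. The following computation is due to M. Ballard, D. Favero, and L. Katzarkov.

\begin{theorem} \label{thm: HH}
 Assume that $w$ defines a smooth hypersurface. Multiplication by polynomials induces an injection $J_j \to \Hom(\Id,(j))$ for each $j$. It is a bijection unless $2j = N(d-2)$.
\end{theorem}

\begin{proof}
 Apply \cite[Theorem 1.2]{BFK} to the scaling action of $\mathbb{G}_m$. It decomposes $\Hom(\Id,(j)[t])$ into summands indexed by the $d$-th roots of unity. For $t=0$, the summand of the identity is $J_j$, acting by multiplication. Every other root of unity fixes only the origin, and it contributes only when $(j,t) = (-N+ud,N-2u)$ for some $u \in \Z$. If $t=0$, this forces $2j = N(d-2)$.
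\end{proof}

\section{The Jacobian ring and annihilators of components} \label{sec: jacobian}

In this section, $w$ defines a smooth hypersurface, $d<N$, and $\cT_w = \langle \cA, \cB \rangle$. Put $M_j := \Hom(\Id,(j))$. When $j \equiv r \pmod d$, the functor $(j)$ is a shift of the Serre functor, so $M_j$ is a Hochschild homology group. The following lemma is a form of the additivity of Hochschild homology \cite{KuzHH}.

\begin{lemma} \label{lem: splitting}
 For $j \equiv r \pmod d$, there are decompositions $M_j = U_j \oplus U'_j$ such that elements of $U_j$ vanish on objects of $\cA$, elements of $U'_j$ vanish on objects of $\cB$, and
 \begin{displaymath}
  R_d \cdot U_j \subseteq U_{j+d}, \qquad R_d \cdot U'_j \subseteq U'_{j+d}.
 \end{displaymath}
\end{lemma}

\begin{proof}
 Let $\beta$ be the inclusion of $\cB$. Its right adjoint, $\beta^!$, lifts to an adjoint quasi-functor, see \cite{Gen}. Set $P := \beta \beta^!$, and complete the counit to a triangle $P \to \Id \to Q$. Then $P$ takes values in $\cB$ and vanishes on $\cA$, while $Q$ takes values in $\cA$ and vanishes on $\cB$.

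 By Equation~\eqref{eq: Serre}, we have $\Hom^{\bullet}(A,B(j)) = 0$ for $A \in \cA$ and $B \in \cB$. So $\Hom^{\bullet}(Q,(j)P)$ is Hochschild cohomology with coefficients in an acyclic bimodule, and it vanishes. By adjunction, we also have
 \begin{displaymath}
  \Hom^{\bullet}(P,(j)Q) \cong \Hom^{\bullet}(\beta,(j)Q\beta) = 0.
 \end{displaymath}
 Consequently, both maps in
 \begin{displaymath}
  \Hom(\Id,(j)P) \to \Hom(P,(j)P) \to \Hom(P,(j))
 \end{displaymath}
 are bijective. Their composition equals the composition
 \begin{displaymath}
  \Hom(\Id,(j)P) \to M_j \to \Hom(P,(j)).
 \end{displaymath}
 Let $U_j$ be the image of the first of these two maps and $U'_j$ the kernel of the second. Then $M_j = U_j \oplus U'_j$. The vanishing statements hold because $PA = 0$ for $A \in \cA$ and $PB \to B$ is an isomorphism for $B \in \cB$. Finally, both maps commute with composition with any morphism $(j) \to (j+d)$.
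\end{proof}

The next argument is of the same type as R. Donagi's symmetrizer lemma \cite{Don}.

\begin{proposition} \label{prop: annihilation}
 If $0 < 2r < d$, then $\m^r$ annihilates all objects of $\cA$ or all objects of $\cB$.
\end{proposition}

\begin{proof}
 Since $N > d$ and $d$ divides $N+r$, we have $N \geq 2d-r > d+r$. Therefore
 \begin{equation} \label{eq: socle bound}
  2r < d + r < N(d-2).
 \end{equation}
 Moreover, $r \leq d-2$. By Theorem~\ref{thm: HH}, $M_r = J_r = R_r$. In view of Lemma~\ref{lem: splitting}, it is enough to show that $U_r = 0$ or $U'_r = 0$.

 Let $f \in U_r$ and $f' \in U'_r$. For any $u \in R_{d-r}$, the product $(uf')f = (uf)f'$ lies in $U_{r+d} \cap U'_{r+d} = 0$. By Theorem~\ref{thm: HH}, it vanishes in $J_{r+d}$. The ring $J$ is Artinian and Gorenstein, is generated in degree one, and has its socle in degree $N(d-2)$. So \eqref{eq: socle bound} implies that $ff' = 0$ in $J_{2r}$.

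 Suppose that $U_r$ and $U'_r$ are both nonzero. As $\op{dim} R_r \geq 3$, one of them has dimension at least two. The Jacobian ideal then contains two linearly independent forms of degree $2r$ with a common factor of degree $r$. This is impossible if $2r < d-1$. If $2r = d-1$, the two forms extend to a basis of the span of the $\partial_i w$. Such a basis is a regular sequence, so they cannot have a common factor.
\end{proof}

\section{Changing the potential} \label{sec: potential}

We now allow any $w \in R_d$. The following lemma is an analogue, for factorizations, of J.-C. Tougeron's finite determinacy theorem \cite{Tou}. Its second assertion is what lets us carry semi-orthogonality from one potential to another.

\begin{lemma} \label{lem: one step}
 Let $(E,D)$ be a minimal factorization of $w$ which is annihilated by $\m^{\ell}$, where $1 \leq \ell < d/2$. Let $\mu \in R_d$ be a scalar multiple of a monomial. Then there is a minimal factorization $(E,D')$ of $w + \mu$, together with an isomorphism of dg $S$-modules
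 \begin{displaymath}
  \varphi: \End_S(E,D') \to \End_S(E,D)
 \end{displaymath}
 which is the identity modulo $\m$. In particular, $(E,D')$ is annihilated by $\m^{\ell}$.
\end{lemma}

\begin{proof}
 Write $p\mu = v f f'$ with $f,f' \in R_{\ell}$ and $v \in pR_{d-2\ell}$. Choose homogeneous $h$ and $h'$ with $[D,h] = f$ and $[D,h'] = f'$. Set $u := vf'$ and $\eta := vh'$. Since $d > 2\ell$, we have
 \begin{displaymath}
  [D,\eta] = u, \qquad \eta \in \m \End_S(E).
 \end{displaymath}
 The bidegrees of $h$, $\eta$, and $u$ are $(-1,\ell)$, $(1,-\ell)$, and $(2,-\ell)$.

 Define $H_0 := h$ and $H_{k+1} := h - \eta H_k^2$. All of these have bidegree $(-1,\ell)$, and $H_{k+1} - H_k \in \m^{k+1}\End_S(E)$. So the sequence stabilizes at an odd endomorphism $H$ satisfying
 \begin{equation} \label{eq: H}
  H = h - \eta H^2.
 \end{equation}
 Let $\Omega := [D,H] + uH^2 - f$. As $H$ commutes with $f - uH^2$,
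 \begin{displaymath}
  [D,H^2] = [D,H]H - H[D,H] = \Omega H - H \Omega.
 \end{displaymath}
 Applying $[D,-]$ to Equation~\eqref{eq: H} gives $[D,H] = f - uH^2 + \eta [D,H^2]$, that is,
 \begin{displaymath}
  \Omega = \eta(\Omega H - H\Omega).
 \end{displaymath}
 Hence $\Omega \in \m^k \End_S(E)$ for all $k$, and $\Omega = 0$. Set $D' := D + uH$. Then $D' \equiv D$ modulo $\m$, and
 \begin{displaymath}
  (D')^2 = pw + u([D,H] + uH^2) = pw + uf = p(w+\mu).
 \end{displaymath}

 On $\End_S(E)$, consider the $S$-linear operators $\delta := [D,-]$ and $\sigma := [H,-]$, and let $\lambda$ be left multiplication by $\eta$. They satisfy
 \begin{displaymath}
  \delta \lambda + \lambda \delta = u, \qquad \delta\sigma + \sigma\delta + u\sigma^2 = [f,-] = 0.
 \end{displaymath}
 The differential of $\End_S(E,D')$ is $\delta + u\sigma$. Put $\varphi := 1 + \lambda\sigma$. Then
 \begin{displaymath}
  \delta\varphi = \delta + u\sigma - \lambda\delta\sigma = \delta + u\sigma + \lambda\sigma\delta + u\lambda\sigma^2 = \varphi(\delta + u\sigma).
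 \end{displaymath}
 The map $\varphi$ has bidegree $(0,0)$ and is the identity modulo $\m$, so it is invertible.
\end{proof}

\begin{definition}
 An \newterm{approximation} for $w$ is a minimal factorization $E$ of $w$ together with an $S$-linear map $\varepsilon: E \to \kappa$ of bidegree $(0,0)$ such that the chain map
 \begin{displaymath}
  \varepsilon_*: \End_S(E) \to \Hom_S(E,\kappa), \qquad \alpha \mapsto \varepsilon \alpha,
 \end{displaymath}
 is a quasi-isomorphism in internal degree zero. The approximation is \newterm{total} if $\varepsilon_*$ is a quasi-isomorphism in every internal degree.
\end{definition}

Note that $\varepsilon$ is automatically closed, because $E$ is minimal.

\begin{example} \label{ex: approximation}
 Let $\cT_w = \langle \cA, \cB \rangle$, and let $B \to K \to A$ be the decomposition of the stabilized residue field, with $B$ and $A$ minimal. Let $\varepsilon$ be the composition $B \to K \to \kappa$. By Lemma~\ref{lem: residue field}~a), the cone of $\varepsilon_*$ is quasi-isomorphic to $\Hom_S(B,A)$. Semi-orthogonality therefore implies that $(B,\varepsilon)$ is an approximation. If it is total, then $B=0$ or $A=0$ by Lemma~\ref{lem: residue field}~b).
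\end{example}

\begin{proposition} \label{prop: to zero}
 Let $(E,D,\varepsilon)$ be an approximation for $w$ which is annihilated by $\m^{\ell}$, where $1 \leq \ell < d/2$. Then there is an approximation $(E,D_0,\varepsilon)$ for the zero potential, with cohomology of finite length, which is total if and only if $(E,D,\varepsilon)$ is total.
\end{proposition}

\begin{proof}
 Remove the terms of $w$ one at a time using Lemma~\ref{lem: one step}. This produces a minimal factorization $(E,D_0)$ of zero and an isomorphism $\varphi: \End_S(E,D_0) \to \End_S(E,D)$ which is the identity modulo $\m$. The complex $\Hom_S(E,\kappa)$ has zero differential for both $D$ and $D_0$, and $\varepsilon_* \varphi = \varepsilon_*$ because $\varepsilon$ vanishes on $\m E$. So $\varepsilon_*$ is a quasi-isomorphism in the same internal degrees for $D$ as for $D_0$. The cohomology of $(E,D_0)$ is finitely generated and annihilated by $\m^{\ell}$, hence has finite length.
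\end{proof}

\section{The zero potential and extremal weights} \label{sec: weights}

Throughout this section, $(E,D,\varepsilon)$ is an approximation for the zero potential.

\subsection{Equivariance}

Semi-orthogonal decompositions are rigid under connected groups of symmetries \cite{KO}. We need a version of this principle at the level of chains.

\begin{lemma} \label{lem: equivariance}
 Let $\op{SL}_2$ act linearly on $R$, and let it fix $p$. Then $E$ has an algebraic action of $\op{SL}_2$ which preserves bidegrees, is compatible with the $S$-module structure, commutes with $D$, and leaves $\varepsilon$ invariant.
\end{lemma}

\begin{proof}
 Each $\xi \in \mathfrak{sl}_2$ acts on $S$ by a derivation with image in $\m S$. Let $\mathfrak{g}$ be the set of pairs $(\xi,L)$, where $\xi \in \mathfrak{sl}_2$ and $L$ is a $\C$-linear endomorphism of $E$ of bidegree $(0,0)$ such that
 \begin{displaymath}
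  L(fe) = \xi(f)e + fL(e), \qquad [D,L] = 0, \qquad \varepsilon L = 0
 \end{displaymath}
 for $f \in S$ and $e \in E$. This is a Lie algebra. The kernel of $\mathfrak{g} \to \mathfrak{sl}_2$ consists of $S$-linear maps of bidegree $(0,0)$, so $\mathfrak{g}$ is finite dimensional.

 We claim that $\mathfrak{g} \to \mathfrak{sl}_2$ is surjective. Fix a homogeneous basis of $E$, and let $L_0$ be the operator which applies $\xi$ to coordinates. The commutator $[D,L_0]$ is $S$-linear of bidegree $(1,0)$, and it is closed because $D^2 = 0$. Its entries lie in $\m S$, so it is killed by $\varepsilon_*$. Since $\varepsilon_*$ is injective on cohomology in internal degree zero, $[D,L_0] = [D,\alpha]$ for some $S$-linear $\alpha$ of bidegree $(0,0)$.

 Now $L_1 := L_0 - \alpha$ commutes with $D$, and $\varepsilon L_1: E \to \kappa$ is $S$-linear. Since $\varepsilon_*$ is surjective on cohomology in internal degree zero and $\Hom_S(E,\kappa)$ has zero differential, $\varepsilon L_1 = \varepsilon \alpha'$ for some closed $S$-linear $\alpha'$ of bidegree $(0,0)$. Then $(\xi, L_1 - \alpha')$ lies in $\mathfrak{g}$, which proves the claim.

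 By Levi's theorem, $\mathfrak{g} \to \mathfrak{sl}_2$ has a section. The resulting action on each bidegree of $E$ is finite dimensional, so it integrates to $\op{SL}_2$. The multiplication $S \otimes E \to E$ and the maps $D$ and $\varepsilon$ are equivariant for the Lie algebra, and hence for the group.
\end{proof}

\subsection{Extremal weights}

The hypothesis $N \geq d$ provides enough variables for the following choice of action.

\begin{proposition} \label{prop: total}
 Assume that $N \geq d$ and that $E$ has cohomology of finite length. Then $E=0$ or $\varepsilon$ is a quasi-isomorphism. In either case, the approximation is total.
\end{proposition}

\begin{proof}
 The last assertion follows from the first by Lemma~\ref{lem: dg modules}~a). Assume that $E \neq 0$. As $E$ is minimal, it is not contractible, so it is not acyclic. Let $C$ be the cone of $\varepsilon$. By hypothesis,
 \begin{equation} \label{eq: orthogonality}
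  \coh^{\bullet}(\Hom_S(E,C))_0 = 0.
 \end{equation}

 Let $s$ be the remainder of $N$ upon division by $d$. Then $2s < d+s \leq N$. Let $\op{SL}_2$ act by the standard representation on each pair $(x_i,x_{s+i})$ with $1 \leq i \leq s$, and trivially on
 \begin{displaymath}
  S_0 := \C[x_{2s+1},\ldots,x_N][p,p^{-1}].
 \end{displaymath}
 The diagonal torus acts with weight $1$ on $x_1,\ldots,x_s$ and with weight $-1$ on $x_{s+1},\ldots,x_{2s}$. By Lemma~\ref{lem: equivariance}, the group acts on $E$ and on $C$. Their weight spaces, which we denote by $E_{[m]}$ and $C_{[m]}$, are dg $S_0$-modules with cohomology of finite length. Each $E_{[m]}$ is projective over $S_0$. Since $\kappa$ has weight zero, $C_{[m]} = E_{[m]}[1]$ for $m \neq 0$. A representative of the nontrivial element of the Weyl group gives isomorphisms of dg $S_0$-modules
 \begin{equation} \label{eq: Weyl}
  E_{[m]} \cong E_{[-m]},
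 \end{equation}
 which preserve bidegrees.

 Let $t$ be the largest weight for which $E_{[t]}$ is not acyclic. By \eqref{eq: Weyl} and Lemma~\ref{lem: dg modules}~a), we have $t \geq 0$, and both $E_{[m]}$ and $C_{[m]}$ are contractible over $S_0$ for $|m| > t$.

 We compute the part of $\Hom_S(E,C)$ of weight $2t+s$. Tensoring the Koszul resolution of $S$ over $S \otimes_{S_0} S$ with $E$ gives a finite resolution of $E$ by the dg $S$-modules $S \otimes_{S_0} E \otimes_{\C} \Lambda^q \C^{2s}$. It splits as a sequence of $S$-modules, because $E$ is free. Thus $\Hom_S(E,C)$ is quasi-isomorphic to
 \begin{equation} \label{eq: Koszul}
  \Hom_{S_0}(E,C) \otimes_{\C} \Lambda(\theta_1,\ldots,\theta_{2s}),
 \end{equation}
 where the differential is the sum of that of $\Hom_{S_0}(E,C)$ and $\sum_i [x_i,-] \, \theta_i$. Here $\theta_i$ has bidegree $(1,-1)$ and weight opposite to that of $x_i$. Projection onto the component of a given weight commutes with the differentials and with this quasi-isomorphism.

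 Filter the component of \eqref{eq: Koszul} of weight $2t+s$ by exterior degree. The filtration is finite, and its graded pieces are products of the complexes
 \begin{displaymath}
  \Hom_{S_0}(E_{[m]},C_{[m']}) \otimes \theta_I, \qquad m' - m + \op{wt}(\theta_I) = 2t+s,
 \end{displaymath}
 where $\theta_I$ runs over the monomials in the $\theta_i$. Such a complex is contractible unless $|m| \leq t$ and $|m'| \leq t$. Furthermore, $\op{wt}(\theta_I) \leq s$, with equality only for $\theta_I = \theta_{s+1} \cdots \theta_{2s}$. So the only factor which can have cohomology is
 \begin{displaymath}
  \Hom_{S_0}(E_{[-t]},C_{[t]}) \otimes \theta_{s+1} \cdots \theta_{2s}.
 \end{displaymath}
 Its cohomology is therefore a summand of that of $\Hom_S(E,C)$. As $\theta_{s+1} \cdots \theta_{2s}$ has internal degree $-s$, Equation~\eqref{eq: orthogonality} and the invertibility of $p$ yield
 \begin{displaymath}
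  \Ext^{\bullet}_{S_0}(E_{[-t]},C_{[t]})_j = 0 \quad \text{whenever } j \equiv s \pmod d.
 \end{displaymath}
 The ring $S_0$ has $n = N-2s$ variables, and $-n \equiv s \pmod d$ by the choice of $s$. Taking $j=-n$ in Lemma~\ref{lem: dg modules}~b), we obtain
 \begin{equation} \label{eq: key vanishing}
  \Ext^{\bullet}_{S_0}(C_{[t]},E_{[-t]})_0 = 0.
 \end{equation}

 If $t>0$, then $C_{[t]} = E_{[t]}[1] \cong E_{[-t]}[1]$ by \eqref{eq: Weyl}. This is an isomorphism of internal degree zero between dg-modules which are not acyclic, contradicting \eqref{eq: key vanishing}. Hence $t=0$. Now \eqref{eq: key vanishing} shows that the last map in the triangle
 \begin{displaymath}
  E_{[0]} \to \kappa \to C_{[0]} \to E_{[0]}[1]
 \end{displaymath}
 vanishes in the derived category of $S_0$. Thus $\kappa \cong E_{[0]} \oplus C_{[0]}$ in that category. The cohomology of $\kappa$ has length one and $E_{[0]}$ is not acyclic, so $C_{[0]}$ is acyclic. The other weight spaces of $C$ are contractible. We conclude that $C$ is acyclic.
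\end{proof}

\section{Applications to Kuznetsov components} \label{sec: applications}

We can now prove the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm: annihilated}]
 Let $\cA := \cB^{\perp}$, and let $B \to K \to A$ be the decomposition of $K$, with $B$ and $A$ minimal. By Example~\ref{ex: approximation}, $B$ underlies an approximation for $w$, and it is annihilated by $\m^{\ell}$. Propositions~\ref{prop: to zero} and \ref{prop: total} show that this approximation is total. Hence $B=0$ or $A=0$, so $K$ lies in $\cA$ or in $\cB$. Applying the same argument to $\cB(-j)$, we see that every $K(j)$ lies in $\cA$ or in $\cB$.

 By Lemma~\ref{lem: residue field}~c) and semi-orthogonality, all of the $K(j)$ lie in the same component. If $F$ is a minimal factorization in the other component, then one of $\Hom_S(F,K)$ and $\Hom_S(K,F)$ is acyclic. By Lemma~\ref{lem: residue field}~b), $F=0$.
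\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
 By Theorem~\ref{thm: Orlov}, we may consider a decomposition $\cT_w = \langle \cA, \cB \rangle$, and both of its components are admissible. If $r=0$, then $M_0 = \C$ by Theorem~\ref{thm: HH}, and Lemma~\ref{lem: splitting} says that the identity vanishes on one of the components. If $r>0$, then one of the components is annihilated by $\m^r$, by Proposition~\ref{prop: annihilation}. Theorem~\ref{thm: annihilated}, with $\ell = r$, shows that this component is zero or all of $\cT_w$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: main}]
 By Theorem~\ref{thm: main}, the only nonzero admissible subcategory of $\Ku(X)$ is $\Ku(X)$ itself. Its Hochschild homology contains $M_r = R_r \neq 0$. By \eqref{eq: Serre}, this group lies in degree $\pm(N - 2(N+r)/d)$, which is nonzero since $2r < N(d-2)$. So $\Ku(X)$ is not a phantom and is not generated by an exceptional object. An exceptional object generates an admissible subcategory, so there are none in $\Ku(X)$. Finally, suppose that an object could be inserted into the exceptional collection of \eqref{eq: standard}. Its left mutation through the line bundles preceding it would be an exceptional object of $\Ku(X)$.
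\end{proof}

\begin{example}
 Theorem~\ref{thm: main} applies to every smooth hypersurface of degree $d \geq 3$ whose Fano index, $N-d$, satisfies $d/2 < N-d \leq d$. The first case with $r \geq 2$ is the quintic sixfold in $\P^7$, whose Kuznetsov component is fractional Calabi-Yau of dimension $24/5$. More generally, the theorem covers Fano quintics of dimension congruent to $1$, $2$, or $3$ modulo $5$, and Fano sextics of dimension congruent to $2$, $3$, or $4$ modulo $6$.
\end{example}

\begin{example}
 The hypothesis $N \geq d$ in Theorem~\ref{thm: annihilated} cannot be weakened. If $N < d$, the computation in the proof of Lemma~\ref{lem: residue field}~c) shows that $K$ is exceptional. It generates a proper nonzero admissible subcategory of $\cT_w$ which is annihilated by $\m$.
\end{example}

\begin{remark} \label{rem: remaining}
 Proposition~\ref{prop: total} holds for all $N \geq d$. The inequality $2r<d$ is used in Proposition~\ref{prop: annihilation} and, more seriously, in Lemma~\ref{lem: one step}, which needs each term of $w$ to lie in $\m \cdot \m^{r} \cdot \m^{r}$. For $2r \geq d$, we do not know how to reach the zero potential, and our argument leaves Question~\ref{question: main} open in that range. Any proof there must exclude cubic surfaces, for which $d=3$ and $r=2$.
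\end{remark}

\end{document}
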